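\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[utf8]{inputenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{claim}{Claim}

\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{observation}{Observation}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\newcommand{\ol}{\overline}
\newcommand{\rmQ}{\mathrm{Q}}
\newcommand{\rmr}{\mathrm{r}}
\newcommand{\rme}{\mathrm{e}}
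\newcommand{\rmv}{\mathrm{v}}
\newcommand{\fka}{\mathfrak{a}}
\newcommand{\fkm}{\mathfrak{m}}
\newcommand{\fkn}{\mathfrak{n}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Normal surface singularities are not rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no normal surface singularity over an algebraically closed field is rigid. Its Tjurina number is at least twice the length that measures how far a general hyperplane section is from being Gorenstein, and the base of its miniversal deformation always has positive dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{section1}

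Let $k$ be an algebraically closed field, and let $R$ be the complete local ring of a reduced curve over $k$. The canonical module of $R$ can be realized as a fractional ideal $C$ with
\[
R\subseteq C\subseteq \ol{R},
\]
where $\ol{R}$ is the normalization. The length $\ell_R(C/R)$ vanishes exactly when $R$ is Gorenstein. For the ring of a numerical semigroup $H$ it is the difference $g(H)-n(H)$ between the numbers of gaps and non-gaps, and Herzog and Kumashiro \cite{HK}, answering a question from \cite{HHS}, compared it with the colength of the canonical trace. In this article we show that when the curve is a general hyperplane section of a surface, this length forces the surface to deform. This leads to the solution of an old problem in deformation theory.

By a {\it normal surface singularity} we mean a complete normal local $k$-algebra $(A,\fkn)$ of dimension two, with residue field $k$, which is not regular. Let $\Omega$ be its universally finite module of differentials. The first-order deformations of $A$ are classified by
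\[
T^1(A)=\Ext^1_A(\Omega,A),
\]
and $\tau(A)=\dim_k T^1(A)$ is the {\it Tjurina number}. The space $T^1(A)$ is the tangent space of the base $\Def(A)$ of the formal miniversal deformation of $A$. One calls $A$ {\it rigid} if all its deformations are trivial, that is, if $T^1(A)=0$.

Rigid singularities are plentiful in higher dimension. By Schlessinger's theorem \cite{Sc}, every isolated complex quotient singularity of dimension at least three is rigid. There are also rigid surfaces which are not normal, such as two planes in four-space meeting in a point (see \cite{Ha}). For normal surfaces, part (a) of the following question is a long-standing problem. Part (b) is stronger, since first-order deformations may be obstructed.

\begin{question}\label{mainquest}
Let $A$ be a normal surface singularity.
\begin{enumerate}[{\rm (a)}]
\item (see \cite{Gr, GLS, St}) Is $T^1(A)$ always nonzero?
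\item Does $\Def(A)$ always have positive dimension?
\end{enumerate}
\end{question}

Both answers are positive if $A$ is smoothable, for instance if $A$ is a complete intersection or a rational singularity (\cite{Ar2}). They are also positive if $A$ moves in a nontrivial equisingular family (see \cite{Wa}). Neither source of deformations is always available. Mumford \cite{Mu} and Pinkham \cite{Pi} found cones over curves which cannot be smoothed, and the taut singularities classified by Laufer \cite{La} have no moduli. To our knowledge, no argument covering all normal surface singularities was known.

Write $\rme(A)$, $\rmv(A)$ and $\rmr(A)$ for the multiplicity, the embedding dimension and the Cohen-Macaulay type. We answer both parts of Question \ref{mainquest} in every characteristic.

\begin{theorem}\label{main}
Let $A$ be a normal surface singularity.
\begin{enumerate}[{\rm (a)}]
\item {\rm (Theorem \ref{thmA}):} Let $R=A/yA$ be a general hyperplane section, chosen as in Lemma \ref{section}, and let $R\subseteq C\subseteq\ol{R}$ be a canonical fractional ideal.
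\begin{enumerate}[{\rm (i)}]
\item We have $\tau(A)\ge 2\,\ell_R(C/R)\ge 2(\rmr(A)-1)$.
\item If $A$ is Gorenstein, then $\tau(A)\ge 2\rme(A)-\rmv(A)\ge \rme(A)-1$.
\end{enumerate}
In particular, $A$ is not rigid.
\item {\rm (Theorem \ref{thmB}):} We have $\dim\Def(A)\ge 1$. More precisely, the minimal resolution has a formal deformation which blows down to a deformation of $A$, and whose base has positive dimension and is finite over $\Def(A)$.
\end{enumerate}
\end{theorem}

The two parts have independent proofs. For (a), we project the surface to a plane. The discriminant of the projection measures the reflexive hull of $\Omega\otimes_A\omega_A$, while the normalization of $R$ bounds the image of $\Omega\otimes_A\omega_A$ in this hull. The two lengths differ by at least $2\,\ell_R(C/R)$. For (b), we take the smallest exceptional cycle carrying the geometric genus, and we deform the resolution so that all functions on this cycle survive.

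Part (a) is proved in Section \ref{section2} and part (b) in Section \ref{section3}. In Section \ref{section4} we test the bounds on cones over curves and see that they are sharp.

We write $\ell(*)$ for length, $\mu(*)$ for the minimal number of generators, $\rmQ(*)$ for the total ring of fractions, and $(*)^{**}$ for the reflexive hull. The canonical module of $A$ is $\omega_A$. For canonical modules and local duality we refer to \cite{BH}, and for differentials to \cite{Ku}.

\section{Lower bound for Question \ref{mainquest}(a)}\label{section2}

In this section $(A,\fkn)$ is a normal surface singularity, $e=\rme(A)$, $v=\rmv(A)$, and $x_1,\dots,x_v$ generate $\fkn$. Let $M$ be a maximal Cohen-Macaulay $A$-module of rank $\rho>0$. The case of main interest is $M=\omega_A$. Set
\[
F=(\Omega\otimes_A M)^{**},
\]
and let $G$ be the image of $\Omega\otimes_A M$ in $F$. The module $F$ is maximal Cohen-Macaulay. Since $\Omega$ and $M$ are locally free on the punctured spectrum, the kernel and the cokernel of $\Omega\otimes_AM\to F$ have finite length.

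We begin with a known description of the dual of $T^1(A)$.

\begin{lem}{\rm (cf. \cite{BK})}\label{duality}
The module $\Ext^1_A(\Omega,\Hom_A(M,\omega_A))$ is the Matlis dual of $F/G$. In particular, $\tau(A)=\ell_A(F/G)$ if $M=\omega_A$.
\end{lem}

\begin{proof}
As $M$ is maximal Cohen-Macaulay,
\[
\RHom_A(\Omega,\Hom_A(M,\omega_A))\cong\RHom_A(\Omega\otimes^{\mathrm L}_AM,\omega_A).
\]
For $i>0$ the module $\Tor_i^A(\Omega,M)$ has finite length, so it has no nonzero map to $\omega_A$. The first cohomology of the right-hand side is therefore $\Ext^1_A(\Omega\otimes_AM,\omega_A)$. By local duality, this is the Matlis dual of $H^1_\fkn(\Omega\otimes_AM)\cong H^1_\fkn(G)\cong F/G$.
\end{proof}

The next lemma is an algebraic form of the fact that a general hyperplane contains no limit of tangent planes; see \cite{Sn} for the complex analytic theory.

\begin{lem}\label{section}
There are $k$-linear combinations $x,y$ of $x_1,\dots,x_v$ with the following properties.
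\begin{enumerate}[{\rm (i)}]
\item The ideal $(x,y)$ is a reduction of $\fkn$. Thus $A$ is free of rank $e$ over $P=k[[x,y]]$.
\item The discriminant $\Delta\in P$ of $A$ over $P$ is not divisible by $y$. Thus $R=A/yA$ is reduced.
\item The forms $dx,dy$ are a basis of $\Omega\otimes_A\rmQ(A)$. If $dx_i=\alpha_i\,dx+\beta_i\,dy$, then $\alpha_i$ and $\beta_i$ belong to $A\otimes_PP_{(y)}$, and their images in $\rmQ(R)$ belong to $\ol{R}$.
\end{enumerate}
The element $y$ can be taken outside any given proper closed subset of $kx_1+\dots+kx_v$.
\end{lem}

\begin{proof}
Let $V\subseteq\rmQ(A)$ be the intersection of the local rings of the normalized blow-up of $\fkn$ at the generic points of its exceptional fiber. It is a semilocal principal ideal domain, so $\sum_iV\,dx_i\subseteq\Omega\otimes_A\rmQ(A)$ is free of rank two. Since $k$ is infinite, two general linear combinations $x,y_0$ of the $x_i$ generate a reduction of $\fkn$, and $dx,dy_0$ are a basis of this $V$-module. Write
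\[
dx_i=\alpha_i'\,dx+\beta_i\,dy_0\qquad(\alpha_i',\beta_i\in V).
\]
Put $P=k[[x,y_0]]$. The extension $\rmQ(A)/\rmQ(P)$ is separable, because its module of differentials is zero. Hence $\Delta\ne0$.

The normalized blow-up of $\fkn$ is also that of $(x,y_0)A$. It is thus the normalization in $\rmQ(A)$ of the blow-up of the maximal ideal of $P$. Consequently $V$ is integral over the valuation ring of the order function of $P$. So each of the finitely many elements $\alpha\in\{\alpha_i',\beta_i\}$ satisfies a monic equation whose coefficients are fractions $a/b$, with $a,b\in P$ and $\ord a\ge\ord b$. Moreover $c\alpha\in A$ for some nonzero $c\in P$.

Set $y=y_0-\lambda x$ with $\lambda\in k$. For all but finitely many $\lambda$, the form $y$ divides none of the initial forms of $\Delta$ and of the elements $b,c$. These elements are then units of $P_{(y)}$, and the image of each $a/b$ in $k((x))$ lies in $k[[x]]$. Hence $\alpha\in A\otimes_PP_{(y)}$, and its image in $\rmQ(R)$ is integral over $k[[x]]$. As $\alpha_i=\alpha_i'+\lambda\beta_i$, this proves (iii). Finally, $R$ is free over $k[[x]]$ with nonzero discriminant, so it is reduced.
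\end{proof}

From now on we fix such $x$ and $y$, and we call $R=A/yA$ a {\it general hyperplane section}. Put
\[
F_0=M\,dx\oplus M\,dy\subseteq G\subseteq F.
\]

\begin{lem}\label{index}
The map $F_0/yF_0\to F/yF$ is injective, and its cokernel has finite length at least $2\rho\,\ell_R(\ol{R}/R)$.
\end{lem}

\begin{proof}
Both $F_0$ and $F$ are free $P$-modules of rank $2\rho e$. Let $\varphi\in P$ be the determinant of the inclusion, and let $\mathfrak p$ be a prime of $P$ of height one. Then $A_{\mathfrak p}$ is a semilocal Dedekind domain over which $\Omega_{\mathfrak p}$ and $M_{\mathfrak p}$ are free. Hence
\[
(F/F_0)_{\mathfrak p}\cong(\Omega_{A/P})_{\mathfrak p}^{\oplus\rho}.
\]
The extension $P_{\mathfrak p}\subseteq A_{\mathfrak p}$ of regular rings is a local complete intersection. So the zeroth Fitting ideal of $(\Omega_{A/P})_{\mathfrak p}$ is the Dedekind different (\cite[\S10]{Ku}), whose norm is the discriminant. The length of $(\Omega_{A/P})_{\mathfrak p}$ over $P_{\mathfrak p}$ is therefore the value of $\Delta$ at $\mathfrak p$. It follows that $\varphi=\Delta^\rho$ up to a unit.

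Modulo $y$, the element $\Delta$ becomes the discriminant of $R$ over $k[[x]]$. This is nonzero, and its order is $2\,\ell_R(\ol{R}/R)$ plus the order of the discriminant of $\ol{R}$ over $k[[x]]$. The assertion follows, since the length of the cokernel is the order of $\varphi$ modulo $y$.
\end{proof}

The $R$-module $N=M/yM$ is torsion-free of rank $\rho$, so $\ol{R}N\subseteq N\otimes_R\rmQ(R)$ is a free $\ol{R}$-module of rank $\rho$. Taking $\rho$ general linear combinations of generators of $N$ as a basis, we obtain
\[
R^\rho\subseteq N\subseteq\ol{R}^{\,\rho}.
\]

\begin{prop}\label{bound}
We have
\[
\ell_A(F/G)\ge2\,\ell_R(N/R^\rho)+\max\{0,\ 2\rho e-v\,\mu(M)\}.
\]
\end{prop}

\begin{proof}
By Lemma \ref{index}, we may regard $F/yF$ as a submodule of $\rmQ(R)^{2\rho}$ containing $F_0/yF_0=N\oplus N$. Let $G'$ be the image of $G$ in $F/yF$. It is generated by the pairs $(\alpha_in,\beta_in)$ with $n\in N$. Thus Lemma \ref{section}(iii) gives
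\[
N\oplus N\subseteq G'\subseteq\ol{R}^{\,2\rho}.
\]
Using Lemma \ref{index} again, we get
\begin{align*}
\ell_A(F/G)&\ge\ell_R((F/yF)/G')\\
&\ge2\rho\,\ell_R(\ol{R}/R)-\ell_R(G'/(N\oplus N))\\
&=2\,\ell_R(N/R^\rho)+\ell_R(\ol{R}^{\,2\rho}/G').
\end{align*}
Since $x$ generates a reduction of $\fkn R$, we have $\fkn\ol{R}=x\ol{R}$. Hence $\ol{R}^{\,2\rho}/\fkn\ol{R}^{\,2\rho}$ is a vector space of dimension $2\rho e$. The image of $G'$ in it has dimension at most $\mu(G')\le v\,\mu(M)$. Therefore $\ell_R(\ol{R}^{\,2\rho}/G')\ge2\rho e-v\,\mu(M)$.
\end{proof}

\begin{theorem}\label{thmA}
Let $R$ be a general hyperplane section of $A$, and let $R\subseteq C\subseteq\ol{R}$ be a canonical fractional ideal. Then
\[
\tau(A)\ge2\,\ell_R(C/R)\ge2(\rmr(A)-1).
\]
If $A$ is Gorenstein, then $\tau(A)\ge2e-v\ge e-1$. In all cases $T^1(A)\ne0$.
\end{theorem}

\begin{proof}
Take $M=\omega_A$. Then $\rho=1$, $\mu(M)=\rmr(A)$ and $N\cong\omega_R$, so we may take $N=C$. The bounds $\tau(A)\ge2\,\ell_R(C/R)$ and $\tau(A)\ge2e-v\,\rmr(A)$ follow from Lemma \ref{duality} and Proposition \ref{bound}. Moreover $\ell_R(C/R)\ge\mu(C)-1=\rmr(A)-1$, and $v\le e+1$ by Abhyankar's inequality \cite{Ab}. Finally, $e\ge2$ because $A$ is Cohen-Macaulay and not regular.
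\end{proof}

The same argument applies with other coefficients.

\begin{cor}\label{coefficients}
We have $\Ext^1_A(\Omega,M')\ne0$ for every nonzero maximal Cohen-Macaulay $A$-module $M'$. The map $\Omega\to\Omega^{**}$ is not surjective.
\end{cor}

\begin{proof}
If $M$ is not free, then $N\ne R^\rho$. If $M$ is free, then $2\rho e-v\,\mu(M)=\rho(2e-v)>0$. In either case $F\ne G$ by Proposition \ref{bound}. The first assertion follows from Lemma \ref{duality} with $M=\Hom_A(M',\omega_A)$. The second is the case $M=A$.
\end{proof}

\begin{rem}
If $\rmr(A)\le3$, then $\ell_R(R/\tr_R(\omega_R))\le\tau(A)/2$, where $\tr_R(\omega_R)=(R:C)C$ is the canonical trace. This follows from Theorem \ref{thmA} and the argument of \cite[Theorem 2.4]{HK}, which does not need $R$ to be a semigroup ring. Indeed, suppose that $C\ne R$. Then $C/R$ is a faithful module over $R/(R:C)$, and the canonical module $C^2/C$ of this ring has at most three generators. Over an Artinian local ring of type at most three, a faithful module is at least as long as the ring (\cite{Gu}). Hence $\ell_R(R/\tr_R(\omega_R))\le\ell_R(R/(R:C))\le\ell_R(C/R)$.
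\end{rem}

\section{Families for Question \ref{mainquest}(b)}\label{section3}

The deformations found in Section \ref{section2} are of first order only. To construct families we pass to the resolution. By \cite[Theorem 3.8]{Ar1}, $A$ is the complete local ring of a normal affine surface $X$ at its only singular point. The formal miniversal deformations of $X$ and of $A$ have the same base, and we may shrink $X$ around this point.

Let $\pi\colon Y\to X$ be the minimal resolution, and let $E=\sum_iE_i$ be the reduced exceptional divisor. We do not assume that $E$ has normal crossings. A {\it cycle} is a divisor $\sum_in_iE_i$ with all $n_i\ge0$, also regarded as a subscheme of $Y$. Let $K$ be a canonical divisor and $\Theta$ the tangent sheaf of $Y$, and put $p_g=h^1(\cO_Y)$. We use the following standard facts (see \cite[Chapter 4]{Re}).
\begin{itemize}
\item The curve $E$ is connected, the intersection form on the $E_i$ is negative definite, and $K\cdot E_i\ge0$ for all $i$.
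\item On coherent sheaves on $Y$, the functor $H^1$ is right exact and has finite-dimensional values.
\item If $B$ is a cycle and $\cF$ is locally free of rank $n$, then
\[
\chi(\cF|_B)=-\tfrac n2\,B\cdot(B+K)+c_1(\cF)\cdot B.
\]
\end{itemize}
We also have
\begin{equation}\label{negative}
H^0(\cO_B(B))=0\quad\text{for every cycle }B.
\end{equation}
This follows by induction: if $B\ne0$, choose $E_i\le B$ with $B\cdot E_i<0$, and restrict to $E_i$.

Let $\cS$ be the kernel of the natural map $\Theta\to\cO_E(E)$, that is, the sheaf of vector fields tangent to $E$. It is reflexive, hence locally free of rank two, and $c_1(\cS)=-K-E$. By \eqref{negative}, the map $H^1(\cS)\to H^1(\Theta)$ is injective.

By the theorem on formal functions, $h^1(\cO_B)=p_g$ for large cycles $B$. Let $W$ be a minimal cycle with
\[
h^1(\cO_W)=p_g.
\]
This is the {\it cohomological cycle} of \cite{Re}. It is zero if $p_g=0$.

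All our deformations of $Y$ arise from the following gluing.

\begin{observation}
Choose an affine open set $U_1\subseteq Y$ which meets every $E_i$, on which every $E_i$ is principal, and which has \'etale coordinates $t,u$ with $E\cap U_1$ defined by $t$. The complement of $U_1$ meets $E$ in finitely many points. Choose a section of an ample line bundle which vanishes at none of them, and let $U_2$ be the affine open set where it is nonzero. After shrinking $X$, we have $Y=U_1\cup U_2$. Put $U=U_1\cap U_2$.

Let $\xi_1,\dots,\xi_n\in\Theta(U)$, and let $(\Lambda,\fkm)$ be the ring $k[[s]]=k[[s_1,\dots,s_n]]$. Taylor's formula, with the divided derivatives $\partial^{(a,b)}$ in $t$ and $u$, defines an automorphism
\[
g(f)=\sum_{a,b\ge0}\partial^{(a,b)}(f)\Big(\sum_js_j\xi_j(t)\Big)^a\Big(\sum_js_j\xi_j(u)\Big)^b
\]
of the $\Lambda$-algebra $\cO_Y(U)[[s]]$. Gluing the trivial deformations of $U_1$ and $U_2$ by $g$ gives a formal deformation $\cY$ of $Y$ over $\Lambda$. Its Kodaira-Spencer classes are the classes of the $\xi_j$ in $H^1(\Theta)$.

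On $U$, the ideal of a cycle is locally generated by a power of $t$, so it is preserved by the operators $t^a\partial^{(a,b)}$. For cycles $B$ and $B'$, the following therefore hold for sections over $U$:
\begin{align}
\xi_j\in\Theta(-B)\text{ for all }j\ &\Longrightarrow\ (g-1)\,\cO_Y\subseteq\cO_Y(-B)[[s]],\label{glue1}\\
\xi_j\in\cS(-B)\text{ for all }j\ &\Longrightarrow\ (g-1)\,\cO_Y(-B')\subseteq\cO_Y(-B-B')[[s]].\label{glue2}
\end{align}
\end{observation}

To see that our families remain nontrivial after blowing down, we use a special case of Artin's theorem on simultaneous resolution.

\begin{fact}(\cite[Theorem 1]{Ar2})\label{artin}
Consider the functor which assigns to a $k$-scheme $T$ the set of isomorphism classes of proper morphisms $Y'\to X\times T$ such that $Y'$ is flat over $T$ and every geometric fiber is a minimal resolution. It is represented by a locally quasi-separated algebraic space, locally of finite type over $k$.
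\end{fact}

By uniqueness of the minimal resolution, this space has exactly one point with values in each algebraically closed extension of $k$. Hence it is the spectrum of an Artinian local ring.

The blowing-down argument in the next lemma is well known (cf. \cite[\S1]{Wa}).

\begin{lem}\label{criterion}
Suppose that $\xi_1,\dots,\xi_n$ are linearly independent in $H^1(\Theta)$. Let $\fka\subseteq\fkm$ be an ideal generated by $c$ elements. Assume that over every Artinian quotient $\Lambda'$ of $\Lambda/\fka$, the cycle $W$ lifts to a flat closed subscheme $\cW\subseteq\cY_{\Lambda'}$ such that $H^0(\cO_\cW)\to H^0(\cO_W)$ is surjective. Then $\cY$ blows down to a deformation of $X$ over $\Lambda/\fka$, and the induced morphism $\Spf(\Lambda/\fka)\to\Def(A)$ is finite. In particular,
\[
\dim\Def(A)\ge\dim\Lambda/\fka\ge n-c.
\]
\end{lem}

\begin{proof}
By flatness, lifts of a basis of $H^0(\cO_W)$ generate a free $\Lambda'$-module of rank $h^0(\cO_W)$, and $\chi(\cO_\cW)=\ell(\Lambda')\chi(\cO_W)$. Hence $H^1(\cO_\cW)$ has length at least $p_g\,\ell(\Lambda')$. It is a quotient of $H^1(\cO_{\cY_{\Lambda'}})$, which is generated by $p_g$ elements. The latter module is therefore free. So the two-term \v{C}ech complex of $\cO_{\cY_{\Lambda'}}$ has flat terms and a flat cokernel. Its kernel $H^0(\cO_{\cY_{\Lambda'}})$ is then flat and commutes with base change. The spectra of these kernels form a formal deformation of $X$ over $\Lambda/\fka$, of which $\cY$ is a simultaneous resolution.

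Choose a morphism $\Spf(\Lambda/\fka)\to\Def(A)$ inducing this deformation, and let $\Spf\Lambda''$ be its closed fiber. Over $\Lambda''$ the deformation of $X$ is trivial. Hence $\cY$ defines a morphism from $\Spf\Lambda''$ to the space of Fact \ref{artin}. This morphism is injective on tangent spaces, because the Kodaira-Spencer map of $\cY$ is injective. Thus $\Lambda''$ is a quotient of an Artinian ring, which proves the finiteness.
\end{proof}

The ideal $\fka$ will come from the usual Kuranishi argument, in the following form.

\begin{lem}\label{equations}
Let $L\colon V_0\to V_1$ be a $k$-linear map whose cokernel has finite dimension $c$. Let $\Phi\colon\fkm V_0[[s]]\to\fkm V_1[[s]]$ be a map such that $a\equiv a'$ modulo $\fkm^j$ implies $\Phi(a)\equiv\Phi(a')$ modulo $\fkm^{j+1}$. Then there are $a\in\fkm V_0[[s]]$ and an ideal $\fka\subseteq\fkm$ generated by $c$ elements such that $L(a)\equiv\Phi(a)$ modulo $\fka$.
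\end{lem}

\begin{proof}
Write $V_1=L(V_0)\oplus V'$. Choose a linear map $\sigma\colon V_1\to V_0$ such that $L\sigma$ is the projection onto $L(V_0)$. By successive approximation there is a solution of $a=\sigma\Phi(a)$. Then $\Phi(a)-L(a)\in\fkm V'[[s]]$, and we let $\fka$ be generated by its $c$ coordinates.
\end{proof}

We first treat the case where $W$ misses a component of $E$. This includes the rational singularities, for which the argument is classical (cf. \cite{Ar2, BW}).

\begin{prop}\label{case1}
If $W\not\ge E$, then Lemma \ref{criterion} applies with $n=1$ and $c=0$.
\end{prop}

\begin{proof}
Choose $E_i\not\le W$. As the resolution is minimal, $\chi(\cO_{E_i}(E_i))=E_i^2+1-p_a(E_i)<0$. Hence $H^1(\cO_{E_i}(E_i))\ne0$. The composite $\Theta(-W)\to\Theta\to\cO_{E_i}(E_i)$ has a cokernel of finite length, so it is surjective on $H^1$. Thus some section $\xi_1$ of $\Theta(-W)$ over $U$ has a nonzero class in $H^1(\Theta)$. By \eqref{glue1}, the corresponding $\cY$ contains the trivial deformation of $W$.
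\end{proof}

{\it Until the end of the proof of Proposition \ref{case4}, we assume that $W\ge E$.} Since $H^0(\cO_E)=k$, we have
\[
H^0(\cO_W)=k\oplus I,
\]
where $I$ is the ideal of sections vanishing on $E$. Let $Z=\sum_iz_iE_i$ be the largest cycle with $E\le Z\le W$ on which all elements of $I$ vanish. Put
\[
D=W-Z=\sum_id_iE_i\qquad\text{and}\qquad\cI=\cO_Y(-Z)/\cO_Y(-W)=\cO_D(-Z).
\]
Then $I=H^0(\cI)$. By the maximality of $Z$, a general $h\in I$, viewed as a section of the line bundle $\cI$ on $D$, vanishes identically on no component of the support of $D$. We fix such an $h$. Its existence shows that
\begin{equation}\label{antinef}
Z\cdot E_i\le0\quad\text{if }d_i>0.
\end{equation}
The case $D=0$, in which $I=0$, is allowed.

For a locally free sheaf $\cF$ on $Y$, set
\[
\gamma(\cF)=h^1(\cF|_W)-h^1(\cF|_D).
\]
The image of $H^1(\cF(-D))\to H^1(\cF)$ has dimension $h^1(\cF)-h^1(\cF|_D)$, which is at least $\gamma(\cF)$.

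\begin{prop}\label{case2}
Lemma \ref{criterion} applies with $n=\gamma(\cS)$ and $c=0$.
\end{prop}

\begin{proof}
Choose $\gamma(\cS)$ sections $\xi_j$ of $\cS(-D)$ over $U$ which are independent in $H^1(\cS)\subseteq H^1(\Theta)$. By \eqref{glue2}, the automorphism $g$ preserves the ideal of $W$ and acts as the identity on $\cI$. Hence $W$ lifts, and so does every element of $k\oplus I$.
\end{proof}

The main point is that $\gamma(\cS)$ can vanish only under strong restrictions.

\begin{lem}\label{key}
We have $\gamma(\cS)\ge2(K+W)\cdot E\ge0$. If $\gamma(\cS)=0$, then the following hold.
\begin{enumerate}[{\rm (i)}]
\item The dualizing sheaf $\omega_W=\cO_W(K+W)$ is trivial.
\item If $d_i>0$ and $Z\cdot E_i<0$, then $z_i=1$.
\item Multiplication by $h$ is an isomorphism $H^0(\cS|_D)\to H^0(\cS(-Z)|_D)$.
\item If $d_i=0$ for some $i$, then $\gamma(\Theta)\ge1-Z^2$.
\end{enumerate}
\end{lem}

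\begin{proof}
Put $\kappa_i=(K+W)\cdot E_i$. By the minimality of $W$ and Serre duality, $h^0(\omega_{W-E_i})<h^0(\omega_W)$ for every $i$. So a general section $\eta$ of $\omega_W$ has nonzero restriction to every $E_i$. In particular $\kappa_i\ge0$.

For locally free $\cF$, the exact sequence $0\to\cF(-D)|_Z\to\cF|_W\to\cF|_D\to0$ gives
\begin{equation}\label{gamma}
\gamma(\cF)=\big(h^0(\cF|_W)-h^0(\cF|_D)\big)-\chi(\cF(-D)|_Z).
\end{equation}
Since $D$ has no embedded points, we have injections
\begin{equation}\label{multiply}
\cF|_D\xrightarrow{\ h\ }\cF(-Z)|_D\subseteq\cF|_W.
\end{equation}
Thus the first summand in \eqref{gamma} is nonnegative. By Riemann-Roch,
\begin{align*}
-\chi(\Theta(-D)|_Z)&=2(K+W)\cdot Z-Z^2,\\
-\chi(\cS(-D)|_Z)&=2(K+W)\cdot Z-Z\cdot(Z-E)=\sum_iq_i,
\end{align*}
where $q_i=2z_i\kappa_i-(z_i-1)\,Z\cdot E_i$.

We have $Z\cdot E_i\le\kappa_i$ for every $i$. If $d_i>0$, this follows from \eqref{antinef}. If $d_i=0$, then $D\cdot E_i\ge0$, and so
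\[
Z\cdot E_i\le W\cdot E_i=\kappa_i-K\cdot E_i\le\kappa_i.
\]
Therefore $q_i\ge(z_i+1)\kappa_i\ge2\kappa_i$, which proves the first assertion.

Suppose that $\gamma(\cS)=0$. Then all $q_i$ and $\kappa_i$ vanish, and $h^0(\cS|_W)=h^0(\cS|_D)$. As $\kappa_i=0$ for all $i$, the section $\eta$ has no zeros, whence (i). The equality $q_i=0$ gives (ii), and \eqref{multiply} gives (iii).

For (iv), use (i) and the isomorphism $\Theta\cong\Omega^1_Y(-K)$ to identify the subsheaf $\Theta(-W+E_i)|_{E_i}$ of $\Theta|_W$ with $\Omega^1_Y(E_i)|_{E_i}$. The conormal map $\cO_{E_i}(-E_i)\to\Omega^1_Y|_{E_i}$ is a section of this sheaf which is nonzero at the generic point of $E_i$. It is not in the image of \eqref{multiply}, since that image is supported on $D$. Hence $h^0(\Theta|_W)>h^0(\Theta|_D)$, and \eqref{gamma} gives (iv).
\end{proof}

When $\gamma(\cS)=0$ we allow more vector fields. Obstructions then appear, but there are fewer of them than parameters. In view of \eqref{antinef}, there are two cases.

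\begin{prop}\label{case3}
If $\gamma(\cS)=0$ and $Z\cdot D<0$, then Lemma \ref{criterion} applies with some $n>c$.
\end{prop}

\begin{proof}
Choose a connected component $D_0$ of $D$ with $Z\cdot D_0<0$. Let $B$ be the sum of those $E_i\le D_0$ for which $b_i=-Z\cdot E_i$ is positive, and put $b=-Z\cdot B>0$.

\begin{claim}\label{claim1}
The image of $H^1(\cS(-D+B))\to H^1(\cS)$ has dimension at least $2b$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim1}]
Let $\Gamma$ and $\Gamma'$ be the zero schemes of the section $h$ on $D$ and on $D-B$. They are finite, and their lengths differ by $b$. By Lemma \ref{key}(iii), the connecting map of
\[
0\to\cS|_D\xrightarrow{\ h\ }\cS(-Z)|_D\to\cS(-Z)|_\Gamma\to0
\]
is injective. Compare this with the same sequence on $D-B$. The kernel of $H^0(\cS(-Z)|_\Gamma)\to H^0(\cS(-Z)|_{\Gamma'})$ has dimension $2b$, and it embeds into the kernel of $H^1(\cS|_D)\to H^1(\cS|_{D-B})$. Hence
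\[
h^1(\cS)-h^1(\cS|_{D-B})\ge h^1(\cS|_D)-h^1(\cS|_{D-B})\ge2b.\qedhere
\]
\end{proof}

Let $c$ be the rank of the restriction map $I=H^0(\cO_D(-Z))\to H^0(\cO_B(-Z))$. By Lemma \ref{key}(i), for every cycle $B'\le W$ we may identify the ideal $\cO_Y(-W+B')/\cO_Y(-W)$ of $\cO_W$ with $\omega_{B'}$, compatibly with inclusions. In particular $\cI=\omega_D$.

\begin{claim}\label{claim2}
$c<2b$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim2}]
As $B$ is reduced,
\[
c\le\sum_{E_i\le B}h^0(\cO_{E_i}(-Z))\le\sum_{E_i\le B}(b_i+1)\le2b.
\]
Assume that $c=2b$. Then for each $E_i\le B$ the bundle $\cO_{E_i}(-Z)$ has degree one and two independent sections, so $E_i\cong\mathbb{P}^1$. Moreover, $I$ maps onto $\bigoplus_{E_i\le B}H^0(\cO_{E_i}(-Z))$. Hence a general $h'\in I$ has exactly one zero $p_i$ on each $E_i\le B$, this zero is a smooth point of $E$, and $h'$ has no other zeros on $D_0$.

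Choose $E_i\le B$ for which $d=d_i$ is largest. Choose $f\in I$ whose restriction to $E_i$, as a section of $\cI$, is nonzero at $p_i$, and whose restriction to every other $E_j\le B$ is zero. The power $f^d$, formed in the ring $H^0(\cO_W)$, belongs to $I$. The quotient $f/h'$ is a regular function on $D_0$ away from the points $p_j$. Thus
\[
\theta=(f/h')\,f^d
\]
is a section of $\omega_D$ away from these points, where we extend it by zero outside $D_0$.

By Lemma \ref{key}(ii), each $E_j\le B$ has multiplicity $1$ in $Z$ and $d_j+1$ in $W$. For $j\ne i$, the function $f^d$ vanishes along $E_j$ to order at least $2d\ge d_j+1$. So $\theta=0$ near $p_j$. Near $p_i$, the function $f^d$ generates the subsheaf $\omega_{E_i}\subseteq\omega_D$, and the restriction of $f/h'$ to $E_i$ has a simple pole. The only principal part of $\theta$ is therefore that of a differential on $E_i$ with a simple pole at $p_i$.

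This principal part has a nonzero class in $H^1(\omega_{E_i})$, by the residue theorem. The existence of $\theta$ shows that the class maps to zero in $H^1(\omega_D)$. But $H^1(\omega_{E_i})\to H^1(\omega_D)$ is injective, being dual to the surjection $H^0(\cO_D)\to H^0(\cO_{E_i})=k$. This is a contradiction.
\end{proof}

By Claim \ref{claim1}, there are $n=2b$ sections $\xi_j$ of $\cS(-D+B)$ over $U$ which are independent in $H^1(\Theta)$. By \eqref{glue2}, the cycle $W$ lifts to $\cY$. Furthermore, $g-1$ maps $\cI(U)$ into $\cJ(U)[[s]]$, where
\[
\cJ=\cO_Y(-W+B)/\cO_Y(-W)=\omega_B\subseteq\cI,
\]
and $g-1$ annihilates $\cO_Y(-Z-B)/\cO_Y(-W)$. So the constants and the kernel of $I\to H^0(\cO_B(-Z))$ lift without any condition. It remains to lift $c$ further elements $f\in I$.

A lift of $f$ is given by $a_1\in\fkm\,\cI(U_1)[[s]]$ and $a_2\in\fkm\,\cI(U_2)[[s]]$ with
\[
a_1-a_2=(g-1)(f+a_2).
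\]
Apply Lemma \ref{equations} to this equation, with $L(a_1,a_2)=a_1-a_2$ and
\[
V_1=\cJ(U),\qquad V_0=\{(a_1,a_2)\in\cI(U_1)\oplus\cI(U_2):a_1-a_2\in V_1\}.
\]
The cokernel of $L$ is the image of $H^1(\omega_B)\to H^1(\omega_D)$. The dual map $H^0(\cO_D)\to H^0(\cO_B)$ has rank one, because $B$ is reduced and lies in one connected component of $D$. Hence each $f$ lifts modulo a single element of $\fkm$. These $c$ elements generate the required ideal $\fka$, and $c<n$ by Claim \ref{claim2}.
\end{proof}

In the last case we keep $D$ fixed, but we no longer require the components of $Z$ to lift separately.

\begin{prop}\label{case4}
If $\gamma(\cS)=0$ and $Z\cdot D=0$, then Lemma \ref{criterion} applies with $n=1-Z^2$ and $c=-Z^2$.
\end{prop}

\begin{proof}
By \eqref{antinef}, we have $Z\cdot E_i=0$ whenever $d_i>0$. Hence $h$ has no zeros on $D$, and $\cO_D(Z)\cong\cO_D$. Since $Z^2<0$, some $d_i$ is zero. By Lemma \ref{key}(iv), there are $n=1-Z^2$ sections $\xi_j$ of $\Theta(-D)$ over $U$ which are independent in $H^1(\Theta)$. By \eqref{glue1}, the corresponding $\cY$ contains the trivial deformation $\cD$ of $D$ as a relative Cartier divisor.

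Let $\zeta$ be the canonical section of $\cO_Y(Z)$, and put
\[
V_1=H^0(U,\cO_Y(Z-D)),\qquad J=H^0(U,\cO_Y(-D)).
\]
We let $g$ act on the sections of $\cO_Y(Z)$ over $U$ by means of a trivialization over $U_1$. By \eqref{glue1}, $g-1$ maps these sections into $V_1[[s]]$. For $b\in\fkm J[[s]]$, gluing by $(1+b)g$ defines a line bundle $\cL$ on $\cY$ which lifts $\cO_Y(Z)$. Its restriction to $\cD$ is the trivial deformation of $\cO_D(Z)$. A lift of $\zeta$ to $\cL$ is given by sections $\zeta+a_1$ over $U_1$ and $\zeta+a_2$ over $U_2$ with $\zeta+a_1=(1+b)\,g(\zeta+a_2)$, that is,
\begin{equation}\label{lift}
a_1-a_2-b\zeta=(g-1)(\zeta+a_2)+b\,\big(g(\zeta+a_2)-\zeta\big).
\end{equation}

Let $V_0$ be the space of triples $(a_1,a_2,b)$ with $a_i\in H^0(U_i,\cO_Y(Z))$, $a_1-a_2\in V_1$ and $b\in J$. The left-hand side of \eqref{lift} defines a linear map $L\colon V_0\to V_1$, and the right-hand side defines a map $\Phi$ as in Lemma \ref{equations}. Since $\cO_Y(Z)/\zeta\,\cO_Y(-D)=\cO_W(Z)$, the cokernel of $L$ is the image of the first map in the exact sequence
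\[
H^1(\cO_Z(Z-D))\to H^1(\cO_W(Z))\to H^1(\cO_D(Z))\to0.
\]
Its dimension is therefore
\[
c=h^0(\cO_W(Z))-h^0(\cO_D(Z))-\chi(\cO_Z(Z-D)).
\]
The sequence $0\to\cO_D\to\cO_W(Z)\to\cO_Z(Z)\to0$ and \eqref{negative} give
\[
h^0(\cO_W(Z))=h^0(\cO_D)=h^0(\cO_D(Z)).
\]
By Lemma \ref{key}(i), $Z\cdot(Z+K)=-Z\cdot D=0$. Hence $\chi(\cO_Z(Z-D))=Z^2$, and $c=-Z^2$.

By Lemma \ref{equations}, equation \eqref{lift} has a solution modulo an ideal $\fka\subseteq\fkm$ with $c$ generators. Over an Artinian quotient of $\Lambda/\fka$, the lifted section defines a relative Cartier divisor $\cZ$, and $\cW=\cZ+\cD$ lifts $W$. The ideal of $\cZ$ in $\cO_\cW$ is $\cL^{-1}|_\cD$, which is the trivial deformation of $\cI$. Hence every element of $k\oplus I$ lifts to $\cW$.
\end{proof}

\begin{theorem}\label{thmB}
Let $A$ be a normal surface singularity. Its minimal resolution has a formal deformation which blows down to a deformation of $A$, and whose base has positive dimension and is finite over $\Def(A)$. In particular, $\dim\Def(A)\ge1$.
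\end{theorem}

\begin{proof}
It suffices to show that Lemma \ref{criterion} applies with $n>c$. If $W\not\ge E$, this is Proposition \ref{case1}. If $W\ge E$ and $\gamma(\cS)>0$, it is Proposition \ref{case2}. Otherwise $\gamma(\cS)=0$, and $Z\cdot D\le0$ by \eqref{antinef}. Then Proposition \ref{case3} or Proposition \ref{case4} applies.
\end{proof}

\section{The invariants in cones over curves}\label{section4}

We now compare our bounds with the true values in a class where these are known. Assume that $k$ has characteristic zero. Let $E$ be a smooth projective curve of genus $g$, and let $\cL$ be a line bundle on $E$ of degree $e\ge\max\{2,2g+1\}$. Let $A$ be the completion of $\bigoplus_{j\ge0}H^0(\cL^j)$. This graded ring is generated in degree one, and we take $x_1,\dots,x_v$ to be a basis of $H^0(\cL)$.

\begin{prop}\label{cones}
For a general hyperplane section $R$ of $A$, we have
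\[
\ell_R(C/R)=\begin{cases}e-2&\text{if }g=0,\\2g-2&\text{if }g\ge1.\end{cases}
\]
\end{prop}

\begin{proof}
The ring $R$ is the completed coordinate ring of $e$ distinct points. By Riemann-Roch its Hilbert function is $1,\,e-g,\,e,\,e,\dots$, so $\ell_R(\ol{R}/R)=e-1+g$. The conductor $R:\ol{R}$ contains all forms of degree at least two. Its part of degree one is spanned by the linear forms which vanish at all the points but one. Such a form, nonzero at the point $p$, exists if and only if $h^0(\cO_E(p))=2$, that is, $g=0$. Hence $\ell_R(R/(R:\ol{R}))$ equals $1$ if $g=0$, and $1+e-g$ otherwise. By canonical duality this length equals $\ell_R(\ol{R}/C)$. Subtracting it from $\ell_R(\ol{R}/R)$ gives the result.
\end{proof}

Both bounds of Theorem \ref{main}(a) are attained, and the families of Theorem \ref{main}(b) may account for all deformations.

\begin{ex}
\begin{enumerate}[{\rm (a)}]
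\item Let $g=0$ and $e\ge3$. Then $\tau(A)=2e-4$ by \cite{Pi}, and $\rmr(A)=e-1$. Thus
\[
\tau(A)=2\,\ell_R(C/R)=2(\rmr(A)-1).
\]
So Theorem \ref{main}(a)(i) is sharp for every type $\rmr(A)\ge2$. For $g=0$ and $e=2$, we have $\tau(A)=1=2\rme(A)-\rmv(A)$.
\item Let $E$ be non-hyperelliptic of genus $g\ge3$, and let $e$ be large. By \cite{Mu}, all deformations of $A$ come from deformations of the pair $(E,\cL)$. Hence
\[
\tau(A)=\dim\Def(A)=4g-3,
\]
whereas $2\,\ell_R(C/R)=4g-4$. Here $W=Z=E$ and $D=0$. The Euler vector field is a nonzero section of $\cS|_E$, so \eqref{gamma} gives $\gamma(\cS)\ge4g-3$. Thus the family of Proposition \ref{case2} has the full dimension of $\Def(A)$. Since $e$ is arbitrarily large, this example also shows that the Gorenstein hypothesis in Theorem \ref{main}(a)(ii) cannot be dropped.
\end{enumerate}
\end{ex}

Neither proof applies to the curve $R$ itself, and we leave the one-dimensional problem open.

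\begin{question}(see \cite{Gr})
Is there a singular reduced curve germ which is rigid?
\end{question}

\end{document}
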